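\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title{Local geometry of the central path of a random linear program:\\ Self-coupled Newton matrices and average-case iteration bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of iterations that interior-point methods need on Todd's Gaussian model of linear programs, with $n$ variables and a proportional number of constraints. The known bound is $O(\sqrt n\log n)$, and its factor $\sqrt n$ is inherited from the worst case. In 1993, Mizuno, Todd and Ye predicted from a nonrigorous independence assumption that this factor should be $n^{1/4}$ for their predictor--corrector method, and logarithmic for methods with long steps.

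We prove that the predictor--corrector method needs $\Theta(n^{1/4})$ iterations in expectation to halve the initial duality gap, and $O(n^{1/4}\log n)$ to find the exact optimum. We also give a long-step method that finds the exact optimum after $O(\log^{3/2}n)$ matrix factorizations in expectation. The difficulty is that the weights in the Newton matrix $ADA^\top$ depend on $A$. We compute the exact law of the constraint space given a point of the central path, and show that this dependence amounts to a rank-two correction and a determinantal weight of polynomial size.
\end{abstract}

\section{Introduction}
\subsection{Background}
Why do interior-point methods need so few iterations? Is a typical linear program easier for them than the worst one, and by how much? On a program with $n$ nonnegative variables, path-following methods halve the duality gap in $O(\sqrt n)$ Newton steps \cite{Ren,Wri}. Lee and Sidford \cite{LS} replaced $n$ by the rank of the constraint matrix, up to logarithms, which gives no gain when the two are proportional. There are programs on which the classical bound is nearly attained \cite{DNT}. In computations, however, iteration counts grow very slowly with the dimension \cite{Gon12}.

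For the simplex method, the analogous discrepancy was explained by probabilistic analysis \cite{Bor,Sma,ST04}. For interior-point methods, Mizuno--Todd--Ye \cite{MTY} proposed the following picture.
\begin{enumerate}
\item The predictor--corrector method, which stays in a Euclidean neighborhood of the central path, should typically halve the gap in $O(n^{1/4})$ iterations.
\item Methods whose steps are limited only by an $\ell^\infty$ condition should typically halve the gap in $O(\log n)$ iterations.
\end{enumerate}
Their argument assumes that at every iteration the rescaled null space of the constraints is uniformly distributed. As they stress, this is not rigorous: the rescaling is itself a function of the constraints. See \cite[Chapter 6]{Yebook} for an account of these ``anticipated'' bounds.

Rigorous results have followed a different route. Todd \cite{Todd} introduced Gaussian models of feasible programs, and Ye \cite{Ye94} showed that they are solved exactly in $O(\sqrt n\log n)$ iterations with high probability. Anstreicher--Ji--Potra--Ye \cite{AJPY} treated infeasible starts, and Huhn and Borgwardt \cite{HB} treated rotation-invariant models. Spielman and Teng \cite{ST03} and Dunagan--Spielman--Teng \cite{DST} obtained smoothed bounds. In these works, randomness controls how far the path must be followed, while the speed along the path is estimated as in the worst case. That speed is governed by a curvature integral due to Sonnevend--Stoer--Zhao \cite{SSZ}, see also \cite{ZS,MT}, which they bounded for certain structured programs. Dedieu--Malajovich--Shub \cite{DMS} bounded the average Euclidean curvature of the path, but this does not bound iteration counts. We know of no earlier proof of an $o(\sqrt n)$ bound for an interior-point method on these random models when the number of constraints is proportional to $n$.

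Our method comes from a different subject. Ben Arous--Gheissari--Huang--Jagannath \cite{BGHJ} studied Hessians of empirical risks, which are \emph{self-coupled} matrices $ADA^\top$ whose diagonal factor $D$ depends on finitely many projections of the Gaussian matrix $A$. They split off those projections, so that the remainder is independent of $D$, and recovered the effect of the coupling from a linear system of bounded size. We apply this idea to the Newton matrix of a linear program.

\subsection{Our contributions}
On the central path, the Newton matrix is $ADA^\top$, where $D$ is found by solving a convex program involving all of $A$. The matrix $D$ also becomes very ill-conditioned near the optimum. The results of \cite{BGHJ} therefore do not apply. However, the event that a \emph{given} point is central involves $A$ through only two conditions: one vector lies in its kernel, and another lies in its row space. We isolate these two directions and obtain the following.
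\begin{itemize}
\item \emph{An exact decoupling.} Given the central point, the row space of $A$ is a rank-two modification of the row space of an independent Gaussian matrix, reweighted by explicit determinants: Theorem~\ref{thm:law}.
\item \emph{Delocalization.} The rescaled tangent to the path obeys nearly the same $\ell^4$ and $\ell^\infty$ bounds as a standard Gaussian vector, down to the scale at which the optimal basis is visible: Theorem~\ref{thm:deloc}.
\item \emph{Iteration bounds.} Prediction 1 holds, and the exponent $1/4$ is sharp: Theorem~\ref{thm:pc}. A long-step method achieves a polylogarithmic count: Theorem~\ref{thm:long}.
\end{itemize}
We state the algorithmic results first, and then the random matrix results behind them.

\subsection{Interior-point methods on Todd's model}
Fix $\delta\in(0,1/2]$ and suppose that $\delta n\le m\le(1-\delta)n$. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\delta$, and $n$ is large in terms of $\delta$. Products, quotients and functions of vectors are taken entrywise. We write $\one$ for the all-ones vector, $\|\cdot\|$ for the Euclidean or operator norm, $P_V$ for the orthogonal projection onto $V$, and $X=\diag(x)$.

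Let $A\in\R^{m\times n}$ have i.i.d.\ standard Gaussian entries, columns $a_1,\dots,a_n$, and row space $V$. We consider the basic case of the model of \cite{Todd}, namely the dual pair
\begin{equation}\label{eq:LP}
\min\{\one^\top x: Ax=A\one,\ x\ge0\},\qquad \max\{(A\one)^\top y: A^\top y+s=\one,\ s\ge0\}.
\end{equation}
A pair $(x,s)$ is \emph{strictly feasible} if $x\in\one+V^\perp$, $s\in\one+V$ and $x,s>0$. Its duality gap is $x^\top s$. For each $\mu>0$ there is a unique strictly feasible pair $(x(\mu),s(\mu))$ with $xs=\mu\one$, and it is smooth in $\mu$ \cite{Wri}. This is the \emph{central path}, and $x(1)=s(1)=\one$. Replacing $V$ by $V^\perp$ exchanges $x$ with $s$ and $m$ with $n-m$. We refer to this symmetry as \emph{duality}.

Almost surely \eqref{eq:LP} has a unique optimal basis $B_*$. We say that an iterate $(x,s)$ \emph{solves} the program if $\{j:x_j>s_j\}=B_*$. One checks this, and obtains the exact optimum, by solving two $m\times m$ linear systems.

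For a strictly feasible pair, let $(\hat p,\hat q)$ be the unique solution of
\begin{equation}\label{eq:dir}
\hat p+\hat q=\one,\qquad x\hat p\in V^\perp,\qquad s\hat q\in V.
\end{equation}
Let $\cN(\rho)$ be the set of strictly feasible pairs with $\|xs/\mu-\one\|\le\rho$, where $\mu=x^\top s/n$.

\begin{defn}[The predictor--corrector method of \cite{MTY}]
Start from $(\one,\one)$. Given $(x,s)\in\cN(1/4)$, move along $(x(\one-t\hat p),s(\one-t\hat q))$, $t\ge0$, for as long as this pair remains in $\cN(1/2)$. At the new point, add the solution $(\Delta x,\Delta s)\in V^\perp\times V$ of $s\Delta x+x\Delta s=\mu\one-xs$.
\end{defn}

We use the standard fact that the second step maps $\cN(1/2)$ into $\cN(1/4)$ and preserves $\mu$ (\cite{MTY}; \cite[Chapter 5]{Wri}). Let $N(\epsilon)$ be the number of iterations until $\mu\le\epsilon$, and let $N_*$ be the number until the program is solved.

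\begin{thm}[Predictor--corrector]\label{thm:pc}
For every $\epsilon\in[n^{-12},1/2]$,
\[
cn^{1/4}\le \E N(\epsilon)\le Cn^{1/4}\log(1/\epsilon).
\]
Furthermore, $\E N_*\le Cn^{1/4}\log n$.
\end{thm}

To take longer steps, we reuse each factorization for several corrections, in the manner of \cite{Meh,Gon96}. The square root below is the Chen--Harker--Kanzow--Smale smoothing function \cite{Kan}. Modifying a nonlinearity outside an $\ell^\infty$ box is a device also used in \cite{KLS}.

\begin{defn}[The long-step method]\label{def:long}
A \emph{state} is a triple $(\bar x,\bar s,\bar\mu)$ with $(\bar x,\bar s)$ strictly feasible and $\|\bar x\bar s/\bar\mu-\one\|\le1/20$. The first state is $(\one,\one,1)$. Given a state, put $d=\sqrt{\bar x/\bar s}$. For $r\in\R^n$, let $(\Delta x,\Delta s)\in V^\perp\times V$ solve $\Delta x/d+d\Delta s=r$, and put $Qr=\Delta x/d-d\Delta s$. A \emph{trial} at a target $\mu$ starts from $r=0$ and repeats
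\begin{equation}\label{eq:inner}
r\leftarrow\sqrt{4\mu+\min\{(Qr)^2,\mu\}}-2\sqrt{\bar x\bar s}
\end{equation}
$\lceil\log_2n\rceil+12$ times. It \emph{succeeds} if, for the final $r$, the triple $(\bar x+\Delta x,\bar s+\Delta s,\mu)$ is a state.

One iteration is as follows. Let $\ell=\lceil3\sqrt n\rceil$ and $\mu_j=\bar\mu e^{-j/\ell}$. If the trial at $\mu_\ell$ succeeds, accept its output. Otherwise find by bisection $1\le j<\ell$ such that the trial succeeds at $\mu_j$ and fails at $\mu_{j+1}$, and accept the output at $\mu_j$.
\end{defn}

We will see that the trial at $\mu_1$ always succeeds, so the method is well defined and retains the usual worst-case iteration bound. An iteration factors the single matrix $A\diag(d^2)A^\top$ and solves $O(\log^2n)$ systems with it.

\begin{thm}[Long steps]\label{thm:long}
The expected number of iterations that the long-step method takes to solve \eqref{eq:LP} is at most $C\log^{3/2}n$.
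\end{thm}

\begin{rem}
Theorem~\ref{thm:pc} concerns the unmodified method of \cite{MTY}. Theorem~\ref{thm:long} shows that a polylogarithmic count, as in Prediction 2, is attainable. We do not analyze the particular wide-neighborhood methods of \cite{MTY}, whose iterates need not be close to the central path in Euclidean norm.
\end{rem}

\subsection{The self-coupled Newton matrix}
Both theorems follow from estimates on the rescaled tangent
\[
p(\mu)=\mu\,\dot x(\mu)/x(\mu),\qquad q(\mu)=\mu\,\dot s(\mu)/s(\mu).
\]
Differentiating $xs=\mu\one$ shows that $(p,q)$ solves \eqref{eq:dir} at the central point. Thus $p\perp q$, and $q$ is the orthogonal projection of $\one$ onto $XV$:
\[
q=XA^\top(AX^2A^\top)^{-1}AX\one,\qquad \|p\|^2+\|q\|^2=n.
\]
The worst-case analysis uses only the last identity. To do better, we need the law of $V$ given $X$.

Fix $\mu\in(0,1)$. For $x\in\R^n_{>0}$ put
\[
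s=\mu/x,\qquad u=x-\one,\qquad v=s-\one,\qquad \tu=u/x=(\mu\one-s)/\mu,\qquad \tv=xv=\mu\one-x.
\]
Then $x=x(\mu)$ if and only if $v\in V\subset u^\perp$. In that case $u\perp v$ and $\tu\perp\tv$. Let $W\in\R^{m\times n}$ be a standard Gaussian matrix independent of $A$, with row space $U$. Define
\begin{equation}\label{eq:HPi}
H=WX^2W^\top,\qquad \Pi=XW^\top H^{-1}WX=P_{XU},\qquad\Pi'=I-\Pi,
\end{equation}
and the scalars
\begin{equation}\label{eq:abc}
\alpha=\tu^\top\Pi\tu,\qquad\beta=\tv^\top\Pi'\tv,\qquad\gamma=\tu^\top\Pi\tv,\qquad\Delta=\alpha\beta+\gamma^2.
\end{equation}

\begin{thm}[Conditional law]\label{thm:law}
For every bounded measurable $\Phi$, and almost every $x$ with respect to the law of $x(\mu)$,
\[
\E[\Phi(V)\mid x(\mu)=x]=\frac{\E_W\big[\det(H)\,\Delta\,\Phi\big(\R v+(U\cap u^\perp)\big)\big]}{\E_W[\det(H)\,\Delta]}.
\]
\end{thm}

\begin{thm}[Delocalization]\label{thm:deloc}
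For every $\mu\in[n^{-12},1)$,
\[
\E\|q(\mu)\|_4\le Cn^{1/4},\qquad
\E\|q(\mu)\|_\infty\le\begin{cases}C\sqrt{\log n}&\text{if }\mu\le1/2,\\ C\log n&\text{if }\mu>1/2.\end{cases}
\]
The same bounds hold for $p=\one-q$.
\end{thm}

\section{Random matrix theory for the Newton matrix}
In this section we prove Theorems~\ref{thm:law} and~\ref{thm:deloc}. The latter follows from a conditional estimate, which needs very little information about the central point. For $\theta\in(0,1]$, call $x\in\R^n_{>0}$ \emph{$\theta$-spread} if $\|x\|_1\le2n$ and at least $c_0n$ indices satisfy
\[
|x_j-1|\ge c_0\theta\qquad\text{and}\qquad x_j\le1/c_0.
\]
The constant $c_0=c_0(\delta)$ is fixed in Lemma~\ref{lem:spread}.

\begin{thm}\label{thm:cond}
Let $\mu\in[n^{-12},1)$ and $\theta=1-\mu$. Put $\zeta=0$ if $\mu\le1/2$, and $\zeta=(|x-\mu\one|+|s-\mu\one|)/\theta$ otherwise. On the event that $x=x(\mu)$ and $s=s(\mu)$ are both $\theta$-spread,
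\[
\E\big[\|q\|_4\mid x\big]\lesssim n^{1/4}+\|\zeta\|_4,\qquad
\E\big[\|q\|_\infty\mid x\big]\lesssim\sqrt{\log n}\,(1+\|\zeta\|_\infty).
\]
\end{thm}

\subsection{A priori estimates and proof of Theorem~\ref{thm:deloc}}
Let $\mu\le1$. Expanding $u^\top v=0$ gives
\begin{equation}\label{eq:l1}
\|x(\mu)\|_1+\|s(\mu)\|_1=n(1+\mu)\le2n.
\end{equation}
For $\mu\ge1/2$ this gives $\|\dot s\|=\|sq\|/\mu\le4n^{3/2}$, and likewise for $\dot x$. Integrating when $\mu\ge1/2$, and using \eqref{eq:l1} directly otherwise, we get
\begin{equation}\label{eq:crude}
\|x(\mu)-\mu\one\|,\ \|s(\mu)-\mu\one\|\le6n^{3/2}(1-\mu).
\end{equation}
The next lemma is a standard form of Kashin's theorem \cite{Kas}.

\begin{lem}\label{lem:kashin}
If $m\le(1-\delta/2)n$, then with probability at least $1-e^{-cn}$, for all $t\in\R$ and $y\in\R^m$,
\[
cn(|t|+\|y\|)\le\|t\one+A^\top y\|_1\le\sqrt n\,\|t\one+A^\top y\|\le3n(|t|+\|y\|).
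\]
\end{lem}
\begin{proof}
The upper bounds hold when $\|A\|\le3\sqrt n$, which fails with exponentially small probability. Let $t^2+\|y\|^2=1$. The entries of $t\one+A^\top y$ are i.i.d., with density bounded on $[-1/2,1/2]$ by an absolute constant. Hence $\E\exp(-|t+a_1^\top y|/\eta)\le C\eta$, and Markov's inequality gives $\prob(\|t\one+A^\top y\|_1\le2\eta n)\le(C\eta)^n$. The unit sphere has an $\eta/5$-net of size at most $(15/\eta)^{m+1}$. When $\|A\|\le3\sqrt n$, the function $\|t\one+A^\top y\|_1$ is $5n$-Lipschitz. A union bound with $\eta=\eta(\delta)$ small completes the proof.
\end{proof}

\begin{lem}\label{lem:spread}
There is $c_0>0$ such that, with probability at least $1-2e^{-cn}$, both $x(\mu)$ and $s(\mu)$ are $(1-\mu)$-spread for all $\mu\in(0,1)$.
\end{lem}
\begin{proof}
Let $\theta=1-\mu$ and write $s-\mu\one=\theta\one-A^\top y$. On the event of Lemma~\ref{lem:kashin}, the Cauchy--Schwarz inequality shows that at least $c'n$ entries of this vector have modulus at least $c'(\theta+\|y\|)$. By \eqref{eq:l1}, at least $c'n/2$ of these indices also satisfy $x_j+s_j\le4/c'$. For them, $|x_j-1|=|s_j-\mu|/s_j\ge c'^2\theta/4$. The claim for $s$ follows by duality.
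\end{proof}

Near $\mu=1$ we also use a leave-one-out comparison, of the kind used for M-estimators in \cite{EK}.

\begin{lem}\label{lem:loo}
For $\theta\le1/2$ let $Z_i(\theta)=\sup_{1-\theta\le\mu\le1}\big(|x_i(\mu)-\mu|+|s_i(\mu)-\mu|\big)$. Then
\[
\E\|Z(\theta)\|_4\lesssim\theta n^{1/4},\qquad\E\|Z(\theta)\|_\infty\lesssim\theta\sqrt{\log n}.
\]
\end{lem}
\begin{proof}
By duality it is enough to treat the term involving $s_i$. The dual point $y(\mu)$ minimizes $\sum_j\varphi(1-a_j^\top y)$, where $\varphi(s)=s-\mu\log s$. Let $y^{(i)}(\mu)$ minimize the same sum without its $i$th term. This is the dual central path for $A$ with column $i$ deleted, so it is independent of $a_i$, and $y^{(i)}(1)=0$.

The shortened sum is convex. Its gradient is $\varphi'(s_i)a_i$ at $y$ and $0$ at $y^{(i)}$. Monotonicity of the gradient gives
\[
\varphi'(s_i)\,\big(1-a_i^\top y^{(i)}-s_i\big)\ge0.
\]
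Since $\varphi'(s_i)$ has the sign of $s_i-\mu$, the number $s_i$ lies between $\mu$ and $1-a_i^\top y^{(i)}$. Therefore
\[
\sup_{1-\theta\le\mu\le1}|s_i(\mu)-\mu|\le\theta+\int_{1-\theta}^1|a_i^\top\dot y^{(i)}(\mu)|\,d\mu.
\]
Suppose that the shortened matrix satisfies the conclusion of Lemma~\ref{lem:kashin}. By \eqref{eq:l1}, its slack vector satisfies $\|s^{(i)}\|\lesssim\sqrt n$. Thus $\|\dot s^{(i)}\|_1\le\|s^{(i)}\|\|q^{(i)}\|/\mu\lesssim n$, and so $\|\dot y^{(i)}\|\lesssim1$. On this event we use Minkowski's inequality and the Gaussian moments of $a_i$. On its complement we use \eqref{eq:crude}. Together these give $(\E Z_i^r)^{1/r}\lesssim\theta\sqrt r$ for $1\le r\le\log n$. Take $r=4$ and $r=\log n$, and sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
Take expectations in Theorem~\ref{thm:cond}, using Lemma~\ref{lem:loo} when $\mu>1/2$. If $x$ or $s$ is not spread, use $\|q\|\le\sqrt n$ and Lemma~\ref{lem:spread}.
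\end{proof}

\subsection{A deterministic equivalent for the determinant}
In this subsection and the next two, the weights are deterministic and only $W$ is random. We need estimates that are uniform in the condition number of the weights. For $d\in\R^n_{>0}$ let
\[
H_d=W\diag(d)W^\top,\qquad \cF(d)=\min_{t>0}\Big\{\sum_j\log(1+d_jt)-m\log t\Big\}.
\]

\begin{lem}\label{lem:det}
For every $d$, the variable $Y=\det H_d/\E\det H_d$ satisfies $\E Y^2\le n^2$. Moreover, there is an absolute constant $C_1\ge1$ such that, with probability at least $1-n^{-130}$,
\[
\big|\log\det H_d-\log m!-\cF(d)\big|\le C_1\log n.
\]
\end{lem}
\begin{proof}
By the Cauchy--Binet formula, $\det H_d=\sum_{|B|=m}\det(W_B)^2\prod_{j\in B}d_j$. Each $\det(W_B)^2$ is distributed as a product of independent variables $\chi^2_1,\dots,\chi_m^2$. Hence $\E\det H_d=m!\,\mathsf e_m(d)$, where $\mathsf e_m$ is the elementary symmetric polynomial, and $Y$ is a convex combination of the variables $\det(W_B)^2/m!$. By Jensen's inequality,
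\[
\E Y^2\le\prod_{j\le m}(1+2/j)\le n^2,\qquad \E Y^{-1/4}\le\prod_{j\le m}\E(\chi_j^2/j)^{-1/4}\le\prod_{j\le m}(1+C/j)\le n^{C'}.
\]
Thus $|\log Y|\le C\log n$ with the stated probability.

Let $t$ be the minimizer in $\cF(d)$, and let $S$ be a sum of independent Bernoulli variables with means $d_jt/(1+d_jt)$. Then $\E S=m$ and $\prob(S=m)=\mathsf e_m(d)e^{-\cF(d)}$. If the mean of a sum of independent Bernoulli variables is an integer, then it is a mode \cite{Dar}. So $1/(n+1)\le\prob(S=m)\le1$, which completes the proof.
\end{proof}

Given $x\in\R^n_{>0}$, define $\tau>0$, $\pi_j$ and $k$ by
\begin{equation}\label{eq:tau}
\pi_j=\frac{x_j^2}{x_j^2+\tau^2},\qquad\sum_j\pi_j=m,\qquad k=\sum_j\pi_j(1-\pi_j).
\end{equation}
One may think of $k$ as the number of variables that are not yet clearly basic or nonbasic. The minimizer in $\cF(x^2)$ is $t=\tau^{-2}$. At $t=z\tau^{-2}$, the function being minimized equals $\cF(x^2)+\Psi(z)$, where
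\[
\Psi(z)=\sum_j\psi_j(z),\qquad\psi_j(z)=\log(1-\pi_j+\pi_jz)-\pi_j\log z\ge0.
\]
The function $\Psi$ is convex in $\log z$, vanishes at $z=1$, and tends to infinity as $z\to0$.

\subsection{Absence of small outliers}
\begin{lem}\label{lem:edge}
If $k\ge\log n$, then $\lambda_{\min}(H)\ge ck\tau^2$ with probability at least $1-2n^{-130}$.
\end{lem}
\begin{proof}
Let $r=\lfloor k/8\rfloor\ge k/16$, and let $g\in\R^m$ be a standard Gaussian vector. Since $\E g_1^{2r}\ge r!\ge(r/e)^r$,
\[
I:=(2\pi)^{-m/2}\int_{\R^m}\|y\|^{2r}e^{-y^\top Hy/2}\,dy=\frac{\E_g(g^\top H^{-1}g)^r}{\sqrt{\det H}}\ge\frac1{\sqrt{\det H}}\Big(\frac r{e\lambda_{\min}(H)}\Big)^r.
\]
On the other hand, $\E_We^{-y^\top Hy/2}=\prod_j(1+x_j^2\|y\|^2)^{-1/2}$. In polar coordinates, with $t=\|y\|^2$,
\[
\E I=\frac{e^{-\cF(x^2)/2}}{2^{m/2}\Gamma(m/2)}\int_0^\infty t^{r-1}e^{-\Psi(\tau^2t)/2}\,dt.
\]
At $z=2$ we have $z\Psi'(z)=\sum_j\pi_j(1-\pi_j)/(1+\pi_j)\ge k/2$. By convexity, $\Psi(z)\ge\frac k2\log(z/2)$ for $z\ge2$. As $\Psi\ge0$ and $r\le k/8$, the integral is at most $2(2/\tau^2)^r$. Stirling's formula now gives
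\[
\E I\le Cm\,(2/\tau^2)^r\,\big(m!\,e^{\cF(x^2)}\big)^{-1/2}.
\]
By Markov's inequality and Lemma~\ref{lem:det}, with the stated probability $\big(r\tau^2/(2e\lambda_{\min}(H))\big)^r\le n^C$. Taking $r$th roots proves the claim, because $r\ge(\log n)/16$.
\end{proof}

\subsection{Estimates for the decoupled projection}
With $\Pi$ as in \eqref{eq:HPi} and $\tu=\one-1/x$, let
\begin{equation}\label{eq:bars}
\bar\alpha=\sum_j\Pi_{jj}\tu_j^2,\qquad\bar f=\sum_j\Pi_{jj}\tu_j,\qquad M_i=\sum_j\Pi_{ij}^2\tu_j^2.
\end{equation}
Since $\Pi$ is a projection, $\sum_iM_i=\bar\alpha$.

\begin{prop}\label{prop:proj}
Let $x$ be $\theta$-spread. With probability at least $1-n^{-120}$, the following hold.
\begin{enumerate}
\item $\bar\alpha\gtrsim\theta^2n$.
\item If $\theta\ge1/2$, then $\bar f^2\lesssim(k+\log n)\,\bar\alpha$.
\item If $\theta\ge1/2$ and $k\ge32C_1\log n$, then $\max_iM_i\lesssim\bar\alpha/k$.
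\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: choice of a scale.} Differentiation shows that, for $z\le1$,
\[
\psi_j(z)=\int_1^{1/z}\frac{\pi_j(1-\pi_j)(t-1)}{t\,\big(1+(1-\pi_j)(t-1)\big)}\,dt.
\]
Hence $k/8\le\Psi(1/2)\le k/2$. Let $K=\max\{\Psi(1/2),4C_1\log n\}$, so that $K\asymp k+\log n$ and $K\le n$. Choose $z_0\le1/2$ with $\Psi(z_0)=K$, and put $\tau_1=\tau/\sqrt{z_0}$. If $k\ge32C_1\log n$, then $z_0=1/2$.

If $x_j\ge\tau$, then $\pi_j\ge1/2$ and $1-\pi_j\ge\tau^2/(2x_j^2)$. Restricting the integral to $t\ge3/(4z_0)$ gives $\psi_j(z_0)\ge\frac1{48}\min\{1,(1-\pi_j)/z_0\}$. Summing over these $j$,
\begin{equation}\label{eq:count}
\sum_{j:\,x_j\ge\tau}\min\{1,\tau_1^2/x_j^2\}\lesssim K.
\end{equation}
Also $\sum_{x_j<\tau}\pi_j\le2k$. We claim that
\begin{equation}\label{eq:tau1}
\tau_1\lesssim1,\qquad n\tau_1^2\lesssim K.
\end{equation}
Indeed, $m\le\sum_jx_j/(2\tau)\le n/\tau$, so $\tau\le1/\delta$. At most $\delta n/2$ entries of $x$ exceed $4/\delta$, so
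\[
\delta n\le\sum_j\pi_j\le2k+\#\{j:\tau\le x_j\le4/\delta\}+\delta n/2.
\]
With \eqref{eq:count}, this gives $n\min\{1,\tau_1^2\}\lesssim K$. If $\tau_1>1$, it follows that $K\gtrsim n$, so that $z_0=1/2$ and $\tau_1\le\sqrt2/\delta$. This proves \eqref{eq:tau1}.

\smallskip
\emph{Step 2: the lower bound on $\bar\alpha$.} There are at least $cn$ indices with
\begin{equation}\label{eq:S}
x_j\lesssim\tau\qquad\text{and}\qquad|u_j|\gtrsim\theta.
\end{equation}
To see this, note that $\sum_j(1-\pi_j)\ge\delta n$. So at least $\delta n/2$ indices have $1-\pi_j\ge\delta/2$, and hence $x_j\le\tau\sqrt{2/\delta}$. If $\tau\sqrt{2/\delta}\le1/2$, these indices satisfy \eqref{eq:S}. Otherwise $\tau\gtrsim1$, and the indices in the definition of a spread vector do.

For $t>0$ we have
\[
\cF(x^2+tu^2)-\cF(x^2)=\min_{z>0}\Big\{\Psi(z)+\sum_j\log\Big(1+\frac{tu_j^2}{\tau^2/z+x_j^2}\Big)\Big\}.
\]
For $z\le z_0$, the first term is at least $K$. For $z\ge z_0$, the sum is at least $cn\log(1+ct\theta^2/\tau_1^2)$, by \eqref{eq:S}. Since $K\le n$, this is at least $K$ if we take $t=C\tau_1^2K/(\theta^2n)$ with $C$ large. Concavity of $\log\det$ and Lemma~\ref{lem:det} then give
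\[
t\bar\alpha=t\operatorname{tr}\big(H^{-1}W\diag(u^2)W^\top\big)\ge\log\frac{\det H_{x^2+tu^2}}{\det H}\ge K-2C_1\log n\ge\frac K2.
\]
Therefore
\begin{equation}\label{eq:alphalow}
\bar\alpha\gtrsim\theta^2n/\tau_1^2,
\end{equation}
and item 1 follows from \eqref{eq:tau1}.

\smallskip
\emph{Step 3: the bound on $\bar f$.} Let $d(h)$ be obtained from $x^2$ by multiplying the entries with $x_j<\tau$ by $e^h$. By Cauchy--Binet, $\log\det H_{d(h)}$ is convex in $h$. Its derivative at $0$ is $\sum_{x_j<\tau}\Pi_{jj}$. Apply Lemma~\ref{lem:det}, and bound $\cF(d(1))$ by the value at $t=\tau^{-2}$, to get
\[
\sum_{x_j<\tau}\Pi_{jj}\le\log\frac{\det H_{d(1)}}{\det H}\le\sum_{x_j<\tau}\log\big(1+(e-1)\pi_j\big)+2C_1\log n\lesssim K.
\]
By \eqref{eq:count}, it follows that $\sum_{x_j\le\tau_1}\Pi_{jj}\lesssim K$. By Cauchy--Schwarz, the indices with $x_j\le\tau_1$ contribute at most $C\sqrt{K\bar\alpha}$ to $|\bar f|$. The other indices contribute at most
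\[
n+\sum_{x_j>\tau_1}\frac1{x_j}\lesssim n+\frac{\sqrt{nK}}{\tau_1}\lesssim\frac{\sqrt{nK}}{\tau_1}\lesssim\sqrt{K\bar\alpha},
\]
where we used \eqref{eq:count}, \eqref{eq:tau1} and \eqref{eq:alphalow} in turn. This proves item 2.

\smallskip
\emph{Step 4: the bound on $M_i$.} Let $w_i$ be the $i$th column of $W$. Since $\tu_j^2\le1+x_j^{-2}$,
\[
M_i\le1+x_i^2\,w_i^\top H^{-1}WW^\top H^{-1}w_i\le1+\frac{\|W\|^2}{\lambda_{\min}(H)}\,\Pi_{ii}\lesssim1+\frac n{k\tau^2},
\]
by Lemma~\ref{lem:edge} and the bound $\|W\|\le3\sqrt n$. Under the hypotheses of item 3 we have $\tau_1^2=2\tau^2\lesssim1$ and $k\le n$. So the right side is $O(\bar\alpha/k)$, by \eqref{eq:alphalow}.

We used Lemma~\ref{lem:det} for three deterministic weight vectors, Lemma~\ref{lem:edge} once, and the bound on $\|W\|$. The total failure probability is at most $n^{-120}$.
\end{proof}

\subsection{Isolating the dependence: proof of Theorem~\ref{thm:law}}
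For a subspace $F$ with orthonormal basis $O_F$, let $J_x(F)=\det(O_F^\top X^2O_F)$. This is the square of the factor by which $X$ changes volumes in $F$. Almost surely $u$ and $v$ are nonzero at $x=x(\mu)$, since otherwise $\one$ would lie in $V$ or $V^\perp$. Let $G_x$ be the group of orthogonal maps fixing $u$ and $v$. When $u,v$ are nonzero and orthogonal, it acts transitively on
\[
\mathbb G_x=\{V:\dim V=m,\ v\in V\subset u^\perp\}.
\]
The next lemma is a Kac--Rice type formula; compare \cite{AW,MBB}. We prove it directly.

\begin{lem}\label{lem:KR}
Given $x(\mu)=x$, the law of $V$ has density proportional to $J_x(V)$ with respect to the $G_x$-invariant probability measure on $\mathbb G_x$.
\end{lem}
\begin{proof}
For fixed $V$, define $\Theta_V(x)=P_Vu-P_{V^\perp}v$ on $\R^n_{>0}$. It vanishes at $x(\mu)$. If $\Theta_V(x)=\Theta_V(x')$, then $(x-x')^\top(1/x-1/x')=0$, which forces $x=x'$. Its derivative $P_V+\mu P_{V^\perp}X^{-2}$ is block triangular with respect to $V\oplus V^\perp$. By Jacobi's identity for complementary minors, its determinant is
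\[
\mathcal J(x,V)=\mu^{n-m}J_{1/x}(V^\perp)=\mu^{n-m}\det(X)^{-2}J_x(V)>0.
\]
Thus $\Theta_V$ is a diffeomorphism onto an open set containing $0$.

Let $\Phi(x,V)$ be continuous, with compact support in the open set where $x>0$ and $u,v$ are linearly independent. Let $\chi_\eta$ be the uniform density on the ball of radius $\eta$ about $0$ in $\R^n$. A change of variables and dominated convergence give
\[
\lim_{\eta\to0}\int\E\big[\Phi(x,V)\,\chi_\eta(\Theta_V(x))\big]\,dx=\E\Big[\frac{\Phi(x(\mu),V)}{\mathcal J(x(\mu),V)}\Big].
\]
Now $\|\Theta_V(x)\|^2=\|P_Vu\|^2+\|P_{V^\perp}v\|^2$ is unchanged when $V$ is replaced by $OV$ with $O\in G_x$, and so is the law of $V$. The left side is therefore unchanged when $\Phi$ is replaced by $\int_{G_x}\Phi(x,OV)\,dO$, which is again continuous and compactly supported. For $V\in\mathbb G_x$, this function is the invariant average of $\Phi(x,\cdot)$ over $\mathbb G_x$. So if we reweight the law of $(x(\mu),V)$ by $1/\mathcal J$, the conditional law of $V$ becomes the invariant one. Undoing the reweighting proves the lemma.
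\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Write $U_0=U\cap u^\perp$ and $V(U)=\R v+U_0$. Almost surely $V(U)\in\mathbb G_x$, and $XU_0=XU\cap\tu^\perp$. For any $w\in U\setminus U_0$,
\[
\frac{J_x(U)}{J_x(U_0)}=\frac{\dist(Xw,XU_0)^2}{\dist(w,U_0)^2}=\frac{(w^\top u)^2/\|\Pi\tu\|^2}{(w^\top u)^2/\|P_Uu\|^2}=\frac{\alpha_0}{\alpha}.
\]
Here $\alpha_0$ and $\Delta_0$ denote the quantities \eqref{eq:abc} with $(P_U,u,v)$ in place of $(\Pi,\tu,\tv)$. Similarly,
\[
\frac{J_x(V(U))}{J_x(U_0)}=\frac{\dist(\tv,XU_0)^2}{\dist(v,U_0)^2}=\frac{\beta+\gamma^2/\alpha}{\Delta_0/\alpha_0}=\frac{\Delta/\alpha}{\Delta_0/\alpha_0}.
\]
Hence $J_x(V(U))\,\Delta_0=J_x(U)\,\Delta$.

Let $dU$ denote the uniform law. The measure $\Delta_0\,dU$ is $G_x$-invariant, and $U\mapsto V(U)$ commutes with $G_x$. Its image is therefore a multiple of the invariant measure on $\mathbb G_x$. By Lemma~\ref{lem:KR}, the conditional law of $V$ is the normalized image of $J_x(U)\,\Delta\,dU$. Finally, $\det H=J_x(U)\det(WW^\top)$, and $WW^\top$ is independent of $U$.
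\end{proof}

\subsection{The reduced system}
When $V=V(U)$, the vector $q$ is the projection of $\one$ onto $\R\tv+(XU\cap\tu^\perp)$. With $f=\tu^\top\Pi\one$ and $g=\tv^\top\Pi'\one$, it is given by
\begin{equation}\label{eq:reduced}
q=\Pi\one-\kappa_1\Pi\tu+\kappa_2\Pi'\tv,\qquad
\begin{pmatrix}\alpha&\gamma\\-\gamma&\beta\end{pmatrix}\begin{pmatrix}\kappa_1\\\kappa_2\end{pmatrix}=\begin{pmatrix}f\\g\end{pmatrix}.
\end{equation}
To check this, note that $\tu\perp\tv$, so the two equations say that $q\perp\tu$ and $\one-q\perp\tv$. Moreover $q-\kappa_2\tv\in XU$, and $\one-q-\kappa_1\tu\perp XU$. Thus $q$ lies in the required subspace and $\one-q$ is orthogonal to it.

The determinant of the system is $\Delta$, which is also a factor of the weight in Theorem~\ref{thm:law}. The weight therefore cancels the denominator:
\begin{equation}\label{eq:cramer}
\Delta\kappa_1=\beta f-\gamma g,\qquad\Delta\kappa_2=\gamma f+\alpha g.
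\end{equation}

We now multiply the columns of $W$ by independent uniform signs $\sigma_j$. This preserves the law of $W$, fixes $H$, and replaces $\Pi_{ij}$ by $\sigma_i\sigma_j\Pi_{ij}$. Write $\E_\sigma$ for the average over the signs. Define $\bar\beta,\bar g,M_i'$ as in \eqref{eq:bars}, with $(\Pi',\tv)$ in place of $(\Pi,\tu)$. All of these quantities are unaffected by the signs, and $\bar\alpha,\bar\beta,\bar f,\bar g$ are the sign averages of $\alpha,\beta,f,g$. Put $\bar\Delta=\E_\sigma\Delta$, and for $M\in\R^n_{\ge0}$ put
\[
[M]_4=\|M\|_2^{1/2},\qquad[M]_\infty=\min\big\{\|M\|_1,\ \|M\|_\infty\log n\big\}^{1/2}.
\]

\begin{lem}\label{lem:signs}
We have $\bar\Delta\ge\bar\alpha\bar\beta$. If $\bar\alpha,\bar\beta>0$ and $\Lambda=1+\bar f^2/\bar\alpha+\bar g^2/\bar\beta$, then for $r\in\{4,\infty\}$,
\begin{equation}\label{eq:signs}
\E_\sigma\big[\Delta\|q\|_r\big]\lesssim\bar\Delta\,\Big\{[\one]_r+\sqrt\Lambda\,\Big(\frac{[M]_r}{\sqrt{\bar\alpha}}+\frac{[M']_r}{\sqrt{\bar\beta}}\Big)\Big\}.
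\end{equation}
\end{lem}
\begin{proof}
For $i<j$, the coefficients of $\sigma_i\sigma_j$ in $\alpha$, $\beta$ and $\gamma$ are $2\Pi_{ij}\tu_i\tu_j$, $-2\Pi_{ij}\tv_i\tv_j$ and $\Pi_{ij}(\tu_i\tv_j+\tu_j\tv_i)$. Therefore
\[
\bar\Delta=\bar\alpha\bar\beta+(\E_\sigma\gamma)^2+\sum_{i<j}\Pi_{ij}^2(\tu_i\tv_j-\tu_j\tv_i)^2\ge\bar\alpha\bar\beta.
\]
Similarly $\E_\sigma f^2=\bar f^2+\sum_{i<j}\Pi_{ij}^2(\tu_i+\tu_j)^2\le\bar f^2+2\bar\alpha$, and $\E_\sigma g^2\le\bar g^2+2\bar\beta$. Also $\E_\sigma\gamma^2\le\bar\Delta$.

For polynomials of degree at most $4$ in independent signs, the $L^1$, $L^2$ and $L^4$ norms agree up to absolute constants \cite[Chapter 9]{OD}. By \eqref{eq:cramer} and H\"older's inequality,
\[
\|\Delta\kappa_1\|_{L^2}\lesssim\bar\beta\sqrt{\Lambda\bar\alpha}+\sqrt{\bar\Delta}\sqrt{\Lambda\bar\beta}\lesssim\bar\Delta\sqrt{\Lambda/\bar\alpha}.
\]
In the same way, $\|\Delta\kappa_2\|_{L^2}\lesssim\bar\Delta\sqrt{\Lambda/\bar\beta}$ and $\|\Delta\|_{L^2}\lesssim\bar\Delta$.

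Up to its sign, the $i$th entry of $\Pi\tu$ is a Rademacher sum of variance $M_i$. Such a sum is sub-Gaussian, and its fourth moment is at most $3M_i^2$. Using also $\|\Pi\tu\|_\infty\le\|\Pi\tu\|$, we obtain $\E_\sigma\|\Pi\tu\|_r^2\lesssim[M]_r^2$ for both values of $r$. Likewise $\E_\sigma\|\Pi'\tv\|_r^2\lesssim[M']_r^2$. Since $\sum_j\Pi_{ij}^2\le1$, we also have $\E_\sigma\|\Pi\one\|_r^2\lesssim[\one]_r^2$. Now apply Cauchy--Schwarz to each term of \eqref{eq:reduced}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cond}}
Fix $x$ such that $x$ and $s$ are $\theta$-spread. The matrix $\Pi'$ is the projection onto $\diag(s)U^\perp$, the subspace $U^\perp$ is uniform of dimension $n-m$, and $\tv=\mu(\one-1/s)$. So Proposition~\ref{prop:proj} also applies to $(\Pi',\tv/\mu)$. In \eqref{eq:tau}, this replaces $\tau$ by $\mu/\tau$ and $\pi_j$ by $1-\pi_j$, and it leaves $k$ unchanged.

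Let $\mathcal E$ be the event that the conclusions of the proposition hold for both projections. It is unaffected by the signs, and $\prob(\mathcal E^c)\le2n^{-120}$. On $\mathcal E$ we have $\bar\alpha\gtrsim\theta^2n$ and $\bar\beta\gtrsim\mu^2\theta^2n$. Note that $[\one]_4=n^{1/4}$ and $[\one]_\infty=\sqrt{\log n}$. We bound the second term in braces in \eqref{eq:signs} on $\mathcal E$, in three cases. In each case $M'$ is treated in the same way as $M$.
\begin{itemize}
\item Suppose $\mu\le1/2$ and $k<32C_1\log n$. Then $\Lambda\lesssim\log n$ and $[M]_r\le\sqrt{\bar\alpha}$. The term is $O(\sqrt{\log n})$ for both values of $r$.
\item Suppose $\mu\le1/2$ and $k\ge32C_1\log n$. Then $\Lambda\lesssim k$, while $[M]_4\le(\bar\alpha\|M\|_\infty)^{1/4}\lesssim\sqrt{\bar\alpha}\,k^{-1/4}$ and $[M]_\infty\lesssim\sqrt{\bar\alpha\log n/k}$. The term is $O(n^{1/4})$ for $r=4$ and $O(\sqrt{\log n})$ for $r=\infty$.
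\item Suppose $\mu>1/2$. Cauchy--Schwarz gives $\Lambda\le1+n$. The matrix $(\Pi_{ij}^2)$ has row and column sums at most $1$, so $[M]_4\le\|\tu\|_4$ and $[M]_\infty\le\|\tu\|_\infty\sqrt{\log n}$. Since $|\tu|,|\tv|\le2\theta\zeta$, the term is $O(\|\zeta\|_4)$ for $r=4$ and $O(\|\zeta\|_\infty\sqrt{\log n})$ for $r=\infty$.
\end{itemize}
Thus $\E_\sigma[\Delta\|q\|_r]\lesssim\bar\Delta\,b_r$ on $\mathcal E$, where $b_r$ is the bound claimed in the theorem.

Let $Y=\det H/\E\det H$. Theorem~\ref{thm:law} and the bound $\|q\|_r\le\sqrt n$ give
\[
\E\big[\|q\|_r\mid x\big]=\frac{\E\big[Y\,\E_\sigma[\Delta\|q\|_r]\big]}{\E[Y\bar\Delta]}\lesssim b_r+\sqrt n\,\frac{\E[Y\bar\Delta;\mathcal E^c]}{\E[Y\bar\Delta;\mathcal E]}.
\]
By \eqref{eq:crude}, we always have $\Delta\le2\|\tu\|^2\|\tv\|^2\lesssim\theta^4n^6\mu^{-2}$. On $\mathcal E$ we have $\bar\Delta\gtrsim\theta^4n^2\mu^2$. By Lemma~\ref{lem:det} and Cauchy--Schwarz, $\E[Y;\mathcal E^c]\le2n^{-59}$, so that $\E[Y;\mathcal E]\ge1/2$. The last term above is therefore $O(n^{4.5}\mu^{-4}n^{-59})$, which is $o(1)$ for $\mu\ge n^{-12}$. \qed

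\section{Detailed analysis of the predictor--corrector method}
The iterates do not lie on the central path, so we need to transfer Theorem~\ref{thm:deloc} to them. The deterministic estimates that do this are of a classical kind \cite{SSZ,ZS,MT}, and the termination argument follows the approach of \cite{Ye94}. We include proofs in the form that we need.

\subsection{Points near the central path}
\begin{lem}\label{lem:prox}
Let $(x,s)$ be strictly feasible, with $\|xs/\mu-\one\|\le\rho\le1/4$ for some $\mu>0$. Let $h=\frac12\log(x/s)-\frac12\log(x(\mu)/s(\mu))$. Then $\|h\|\le\rho$, and $\|\log(x/x(\mu))\|$ and $\|\log(s/s(\mu))\|$ are at most $2\rho$.
\end{lem}
\begin{proof}
With $w=xs/\mu$, we have $x/x(\mu)=\sqrt w\,e^h$ and $s/s(\mu)=\sqrt w\,e^{-h}$. The identity $(x-x(\mu))^\top(s-s(\mu))=0$ becomes
\[
\sum_j2\sqrt{w_j}\,(\cosh h_j-1)=\sum_j(1-\sqrt{w_j})^2.
\]
The left side is at least $\sqrt{3/4}\,\|h\|^2$, and the right side is at most $\rho^2/3$. Thus $\|h\|\le\rho$. Since also $\|\frac12\log w\|\le\rho$, the other bounds follow.
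\end{proof}

\begin{lem}\label{lem:compare}
Let $(x,s)\in\cN(1/4)$, and let $(x',s')$ be strictly feasible. Let $(\hat p,\hat q)$ and $(p',q')$ solve \eqref{eq:dir} at these two points. Then
\[
\max\Big\{\Big\|\hat p-\frac{x'}xp'\Big\|,\ \Big\|\hat q-\frac{s'}sq'\Big\|\Big\}\le2\,\Big\|\Big(\frac{x'}x-\one\Big)p'+\Big(\frac{s'}s-\one\Big)q'\Big\|.
\]
\end{lem}
\begin{proof}
The two vectors on the left add up to minus the vector on the right. They are orthogonal for the inner product with weights $x_js_j$, and these weights lie in $[3\mu/4,5\mu/4]$.
\end{proof}

\subsection{Exact termination}
For a set $B$ of $m$ indices, the corresponding basic solutions of \eqref{eq:LP} are
\[
x_B=\one+A_B^{-1}\sum_{j\notin B}a_j,\qquad s_j=1-a_j^\top A_B^{-\top}\one\quad(j\notin B).
\]
Given $A_B$, each of these entries is a nondegenerate Gaussian variable. So almost surely none of them vanishes, and the optimal basis $B_*$ and optimal pair $(x^*,s^*)$ are unique. Let $\xi=\min_j(x_j^*+s_j^*)$ and $\mu_*=\xi^2/(2n^2)$.

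\begin{lem}\label{lem:term}
A pair as in Lemma~\ref{lem:prox} solves the program if $\mu\le\mu_*$. Moreover,
\[
\E\big[\big(\log(n^{-12}/\mu_*)\big)_+\big]\le20/n.
\]
\end{lem}
\begin{proof}
Orthogonality gives $x(\mu)^\top s^*+s(\mu)^\top x^*=n\mu$. For $j\in B_*$, it follows that $s_j(\mu)\le n\mu/\xi$, so $x_j(\mu)/s_j(\mu)\ge\xi^2/(n^2\mu)\ge2$. By Lemma~\ref{lem:prox}, $x_j/s_j\ge2e^{-1/2}>1$. The case $j\notin B_*$ is symmetric.

For the second claim, fix $B$ and condition on $A_B$ and $\sum_{j\notin B}a_j$. This determines $x_B$ and the mean $\bar s$ of $(s_j)_{j\notin B}$. The vector $(s_j-\bar s)_{j\notin B}$ remains a centered Gaussian, in a space of dimension less than $n$. Scaling a set by $1-\eta$ multiplies its measure under such a law by at least $(1-\eta)^n$. Applying this to the set where all entries exceed $-\bar s$ gives
\[
\prob\big(B=B_*,\ \min_{j\notin B}s_j\le\eta\bar s\big)\le n\eta\,\prob(B=B_*).
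\]
When $B=B_*$ we have $\bar s\ge\|s^*\|/n\ge\|P_{V^\perp}\one\|/n$. Projecting onto a single uniformly random direction in $V^\perp$ shows that $\prob(\|P_{V^\perp}\one\|\le\eta)\le\eta$. Sum over $B$ and use duality to get $\prob(\xi\le\eta^2/n)\le4n\eta$. Hence $\prob(\mu_*\le\epsilon)\le5n^2\epsilon^{1/4}$, and the claim follows by integration.
\end{proof}

\subsection{Proof of the upper bounds in Theorem~\ref{thm:pc}}
Let $R(\mu)=\|p(\mu)\|_4+\|q(\mu)\|_4$, so that $1\le R\le2\sqrt n$. We show that each iteration uses up a constant amount of $\int R\,d\mu/\mu$.

First, $R$ varies slowly. Write $\partial=\mu\,d/d\mu$. Differentiating \eqref{eq:dir} along the path gives
\[
x(p^2+\partial p)\in V^\perp,\qquad s(q^2+\partial q)\in V,\qquad\partial p+\partial q=0.
\]
Thus $\partial q=P_{XV}(p^2)-(I-P_{XV})(q^2)$, and $\|\partial p\|=\|\partial q\|\le R^2$. It follows that $1/R$ is $2$-Lipschitz as a function of $\log\mu$.

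Next, let $(x,s)\in\cN(1/4)$ be an iterate, with $\mu=x^\top s/n$. Apply Lemma~\ref{lem:compare} with $(x',s')=(x(\mu),s(\mu))$. By Lemma~\ref{lem:prox}, the vectors $x'/x-\one$ and $s'/s-\one$ have Euclidean norm at most $1$. Hence $\|\hat p\|_4+\|\hat q\|_4\lesssim R(\mu)$, and so $\|\hat p\hat q\|\lesssim R(\mu)^2$.

Since $x\hat p\perp s\hat q$, a predictor step of length $t$ replaces $\mu$ by $(1-t)\mu$. It replaces the vector $xs/\mu-\one$ by
\[
\frac{xs}\mu-\one+\frac{t^2}{1-t}\,\frac{xs}\mu\,\hat p\hat q.
\]
If $\hat p\hat q=0$, the step reaches the optimum. Otherwise it stops where this vector has norm $1/2$, and the triangle inequality gives
\begin{equation}\label{eq:step}
\frac15\le\frac{t^2}{1-t}\,\|\hat p\hat q\|\le1.
\end{equation}
So $\log\mu$ decreases by at least $c/R(\mu)$. By the Lipschitz bound on $1/R$, the integral of $R\,d\mu/\mu$ over this step is at least $c/(1+2c)$. Therefore, for every $\epsilon\in(0,1)$,
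\begin{equation}\label{eq:Nint}
N(\epsilon)\le1+C\int_\epsilon^1R(\mu)\,\frac{d\mu}\mu.
\end{equation}
The upper bound on $\E N(\epsilon)$ now follows from Theorem~\ref{thm:deloc}. By Lemma~\ref{lem:term}, $N_*\le N(\mu_*)$. Use \eqref{eq:Nint} with $\epsilon=\mu_*$, and split the integral at $n^{-12}$. The upper part has expectation $O(n^{1/4}\log n)$. The lower part has expectation at most $2\sqrt n\cdot20/n$. \qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:pc}}
By rotation invariance,
\[
p(1)=P_{V^\perp}\one=b\one+\sqrt{nb(1-b)}\,\omega,
\]
where $b=\|P_{V^\perp}\one\|^2/n$ concentrates at $1-m/n$ and $\omega$ is uniform on the unit sphere of $\one^\perp$. The empirical law of the entries of $\sqrt n\,\omega$ converges to the standard Gaussian law, together with its fourth moment. So with probability $1-o(1)$, we have $R(1)\lesssim n^{1/4}$, and at least $c_1n$ entries of $p(1)$ exceed $3$. Let $\theta<1/2$ be a small constant, to be chosen. By Lemma~\ref{lem:loo} and Markov's inequality, with probability at least $1/2$ these properties hold together with $\|Z(\theta)\|_4\le C\theta n^{1/4}$. We work on this event.

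Let $(x,s)$ be an iterate with $\mu\ge1-\theta$. We have
\[
\frac1x-\one=\frac{x(\mu)}x\Big(\frac{s(\mu)}\mu-\one\Big)+\Big(\frac{x(\mu)}x-\one\Big).
\]
By Lemma~\ref{lem:prox}, $\|1/x-\one\|_4\lesssim\theta n^{1/4}+1$, and the same holds for $1/s-\one$. Apply Lemma~\ref{lem:compare} with $(x',s')=(\one,\one)$, and then H\"older's inequality, to get
\[
\|\hat p-p(1)\|\lesssim(\theta n^{1/4}+1)\,n^{1/4}.
\]
Choose $\theta$ so small that $\|\hat p-p(1)\|^2\le c_1n/2$ for large $n$. Then at least $c_1n/2$ entries of $\hat p$ are at least $2$, and so $\|\hat p\hat q\|\gtrsim\sqrt n$. By \eqref{eq:step}, the step length is $O(n^{-1/4})$. It therefore takes at least $c\theta n^{1/4}$ iterations to bring $\mu$ below $1-\theta$. \qed

\section{Analysis of the long-step method}
The progress of this method is governed by the $\ell^\infty$ length of the path,
\[
L(\mu,\bar\mu)=\int_\mu^{\bar\mu}\|p(\nu)-q(\nu)\|_\infty\,\frac{d\nu}\nu.
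\]
Since $\|p-q\|=\sqrt n$, we have $1\le\|p-q\|_\infty\le\sqrt n$.

\begin{lem}\label{lem:trial}
Let $(\bar x,\bar s,\bar\mu)$ be a state, and let $\mu\in[\bar\mu/e,\bar\mu]$. If $L(\mu,\bar\mu)\le4/5$, then the trial at $\mu$ succeeds.
\end{lem}
\begin{proof}
Define $h$ by $x(\mu)/d=\sqrt\mu\,e^h$, so that $d\,s(\mu)=\sqrt\mu\,e^{-h}$. Since $\partial\log(x/s)=p-q$ along the path, Lemma~\ref{lem:prox} gives $\|h\|_\infty\le\frac1{20}+\frac12L(\mu,\bar\mu)\le0.45$.

The displacement from $(\bar x,\bar s)$ to $(x(\mu),s(\mu))$ corresponds to
\[
r^*=2\sqrt\mu\cosh h-2\sqrt{\bar x\bar s},\qquad Qr^*=2\sqrt\mu\sinh h.
\]
As $2\sinh(0.45)<1$, the truncation in \eqref{eq:inner} is inactive at $r^*$, and $r^*$ is a fixed point. The map $Q$ is orthogonal, because $\Delta x/d\perp d\Delta s$. The function $z\mapsto\sqrt{4\mu+\min\{z^2,\mu\}}$ is $5^{-1/2}$-Lipschitz. So \eqref{eq:inner} contracts Euclidean distances by a factor of at least $2$.

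Every entry of $r^*$ has modulus at most $2\sqrt\mu$. The final $r$ therefore satisfies $\|r-r^*\|\le2^{-11}\sqrt\mu$. If $(x,s)$ is the output, then $x/d$ and $ds$ are within this Euclidean distance of $\sqrt\mu\,e^h$ and $\sqrt\mu\,e^{-h}$, whose entries lie in $[0.6\sqrt\mu,1.6\sqrt\mu]$. Hence $x,s>0$ and $\|xs/\mu-\one\|\le1/20$. The linear constraints hold by construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Each interval $[\mu_{j+1},\mu_j]$ in Definition~\ref{def:long} contributes at most $\sqrt n/\ell\le1/3$ to $L$. By Lemma~\ref{lem:trial}, the trial at $\mu_1$ always succeeds. If an iteration accepts $j=\ell$, then $L(\mu_j,\bar\mu)\ge1$. If it accepts $j<\ell$, then the trial at $\mu_{j+1}$ failed, so $L(\mu_j,\bar\mu)\ge4/5-1/3\ge2/5$. By Lemma~\ref{lem:term}, the program is solved after at most $1+\frac52L(\mu_*,1)$ iterations.

Split this integral at $1/2$ and at $n^{-12}$. Theorem~\ref{thm:deloc} and Lemma~\ref{lem:term} give
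\[
\E L(\mu_*,1)\lesssim\log n+\sqrt{\log n}\cdot\log n+\frac{\sqrt n}{n}\lesssim\log^{3/2}n.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AJPY} K. M. Anstreicher, J. Ji, F. A. Potra, and Y.~Ye. Probabilistic analysis of an infeasible-interior-point algorithm for linear programming. \emph{Math. Oper. Res.} 24 (1999).
\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BGHJ} G. Ben Arous, R. Gheissari, J. Huang, and A. Jagannath. Local geometry of high-dimensional mixture models: Effective spectral theory and dynamical transitions. arXiv:2502.15655, 2025.
\bibitem{Bor} K. H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis}. Springer, 1987.
\bibitem{Dar} J. N. Darroch. On the distribution of the number of successes in independent trials. \emph{Ann. Math. Statist.} 35 (1964).
\bibitem{DMS} J.-P. Dedieu, G. Malajovich, and M. Shub. On the curvature of the central path of linear programming theory. \emph{Found. Comput. Math.} 5 (2005).
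\bibitem{DNT} A. Deza, E. Nematollahi, and T. Terlaky. How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. \emph{Math. Program.} 113 (2008).
\bibitem{DST} J. Dunagan, D. A. Spielman, and S.-H. Teng. Smoothed analysis of condition numbers and complexity implications for linear programming. \emph{Math. Program.} 126 (2011).
\bibitem{EK} N. El Karoui, D. Bean, P. J. Bickel, C. Lim, and B. Yu. On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013).
\bibitem{Gon96} J. Gondzio. Multiple centrality corrections in a primal-dual method for linear programming. \emph{Comput. Optim. Appl.} 6 (1996).
\bibitem{Gon12} J. Gondzio. Interior point methods 25 years later. \emph{European J. Oper. Res.} 218 (2012).
\bibitem{HB} P. Huhn and K. H. Borgwardt. Interior-point methods: Worst case and average case analysis of a phase-I algorithm and a termination procedure. \emph{J. Complexity} 18 (2002).
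\bibitem{Kan} C. Kanzow. Some noninterior continuation methods for linear complementarity problems. \emph{SIAM J. Matrix Anal. Appl.} 17 (1996).
\bibitem{Kas} B. S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977).
\bibitem{KLS} T. Kathuria, Y. P. Liu, and A. Sidford. Unit capacity maxflow in almost $O(m^{4/3})$ time. \emph{FOCS}, 2020.
\bibitem{LS} Y. T. Lee and A. Sidford. Path finding methods for linear programming. \emph{FOCS}, 2014.
\bibitem{MBB} A. Maillard, G. Ben Arous, and G. Biroli. Landscape complexity for the empirical risk of generalized linear models. \emph{Mathematical and Scientific Machine Learning}, 2020.
\bibitem{Meh} S. Mehrotra. On the implementation of a primal-dual interior point method. \emph{SIAM J. Optim.} 2 (1992).
\bibitem{MTY} S. Mizuno, M. J. Todd, and Y. Ye. On adaptive-step primal-dual interior-point algorithms for linear programming. \emph{Math. Oper. Res.} 18 (1993).
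\bibitem{MT} R. D. C. Monteiro and T. Tsuchiya. A strong bound on the integral of the central path curvature and its relationship with the iteration-complexity of primal-dual path-following LP algorithms. \emph{Math. Program.} 115 (2008).
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{Ren} J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. \emph{Math. Program.} 40 (1988).
\bibitem{Sma} S. Smale. On the average number of steps of the simplex method of linear programming. \emph{Math. Program.} 27 (1983).
\bibitem{SSZ} G. Sonnevend, J. Stoer, and G. Zhao. On the complexity of following the central path of linear programs by linear extrapolation II. \emph{Math. Program.} 52 (1991).
\bibitem{ST03} D. A. Spielman and S.-H. Teng. Smoothed analysis of termination of linear programming algorithms. \emph{Math. Program.} 97 (2003).
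\bibitem{ST04} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51 (2004).
\bibitem{Todd} M. J. Todd. Probabilistic models for linear programming. \emph{Math. Oper. Res.} 16 (1991).
\bibitem{Wri} S. J. Wright. \emph{Primal-Dual Interior-Point Methods}. SIAM, 1997.
\bibitem{Ye94} Y. Ye. Toward probabilistic analysis of interior-point algorithms for linear programming. \emph{Math. Oper. Res.} 19 (1994).
\bibitem{Yebook} Y. Ye. \emph{Interior Point Algorithms: Theory and Analysis}. Wiley, 1997.
\bibitem{ZS} G. Zhao and J. Stoer. Estimating the complexity of a class of path-following methods for solving linear programs by curvature integrals. \emph{Appl. Math. Optim.} 27 (1993).
\end{thebibliography}
\end{document}
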